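\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[margin=28mm]{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\Sph}{\mathbf S^{2}}
\newcommand{\dd}{\,d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dinf}{\Delta_\infty^N}
\newcommand{\sD}{\mathsf D}
\DeclareMathOperator{\diver}{div}

\title{Entire $p$-harmonic functions that vanish faster than they grow\\
and failure of Almgren's monotonicity formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

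\begin{document}
\maketitle

\begin{abstract}
For every $n\ge3$ and all $p\ne2$ sufficiently close to $2$, we construct an entire $p$-harmonic function whose order of vanishing at the origin is strictly larger than its order of growth at infinity. Its blow-up and its blow-down are unique and homogeneous. We regard the first variation in $p$ of the degree of homogeneity as a vector field on harmonic polynomials, and we follow one of its orbits in the span of a planar and an axially symmetric polynomial of high degree. As a consequence, no continuous frequency function that returns the degree of homogeneous solutions is monotone, and Hadamard's three spheres inequality fails with every multiplicative constant. This gives a negative answer to the question whether Almgren's monotonicity formula extends to the $p$-Laplace equation in space.
\end{abstract}

\section{Introduction}

Fix $n\ge2$ and $1<p<\infty$. By a \emph{$p$-harmonic} function in an open set $\Omega\subset\R^n$ we mean a continuous function $u\in W^{1,p}_{\mathrm{loc}}(\Omega)$ such that
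\begin{equation}\label{eq:weak}
 \int_\Omega\langle|\nabla u|^{p-2}\nabla u,\nabla\varphi\rangle\dd x=0
 \qquad\text{for all }\varphi\in C_0^\infty(\Omega).
\end{equation}
It is \emph{entire} if $\Omega=\R^n$. The basic theory can be found in \cite{Lindqvist2006}. We write
\[
 M(u,r):=\max_{|x|\le r}|u(x)|
\]
for the size of $u$ at the scale $r$.

When $p=2$, Almgren's frequency $r\int_{B_r}|\nabla u|^2\dd x\big/\int_{\partial B_r}u^2\dd S$ is a nondecreasing function of $r$ \cite{Almgren1979}. Its limits at zero and at infinity are the order of vanishing and the order of growth, so the first never exceeds the second. Since the work of Garofalo and Lin \cite{GarofaloLin1986}, this monotonicity has been a standard route to doubling estimates and unique continuation. For planar $p$-harmonic functions, quasiregularity of the complex gradient serves as a substitute \cite{Manfredi1988,IwaniecManfredi1989}, and Zhang \cite{Zhang2026} has recently obtained an Almgren-type formula in the plane.

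In dimensions $n\ge3$, unique continuation for the $p$-Laplace equation is a long-standing problem \cite{Lindqvist2006}, and it has been an open question whether the frequency method extends to this setting. Granlund and Marola \cite{GranlundMarola2014} derived unique continuation from a boundedness hypothesis on a generalized frequency. Zhang \cite[Section~5]{Zhang2026} treats higher dimensions under the assumption that there is a nondegenerate homogeneous tangent. There are many ways to define a frequency when $p\ne2$, so testing one candidate cannot decide the question. We show that the inequality between the two orders, which any such formula would imply, is itself false.

\begin{theorem}\label{thm:entire}
There are absolute constants $\delta,c>0$ with the following property. If $n\ge3$ and $0<|p-2|<\delta$, then there are nonzero entire $p$-harmonic functions $u$, $U_0$ and $U_\infty$ in $\R^n$, where $U_0$ and $U_\infty$ are homogeneous of degrees $k_0>1$ and $k_\infty>1$, such that
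\begin{equation}\label{eq:limits}
 \lim_{r\to0}\frac{u(r\,\cdot)}{M(u,r)}=U_0,\qquad
 \lim_{r\to\infty}\frac{u(r\,\cdot)}{M(u,r)}=U_\infty
 \qquad\text{in }C^1_{\mathrm{loc}}(\R^n),
\end{equation}
and
\[
 k_0\ge k_\infty+c\,|p-2|.
\]
When $n=3$, neither $U_0$ nor $U_\infty$ has a critical point other than the origin.
\end{theorem}

No such function exists in the plane, see Remark~\ref{rem:plane}. Our starting point is the recent work of Kauranen and Siltakoski \cite{KauranenSiltakoski2026}. They construct axially symmetric homogeneous solutions with an isolated critical point. They then find the derivative of the degree at $p=2$ by projecting the normalized infinity Laplacian of a harmonic polynomial onto the polynomial itself. We project instead onto all harmonic polynomials of the same degree. This gives a vector field which describes, to first order in $p-2$, how a solution changes from one scale to the next.

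We study this field at the polynomials $q+bh$, where $q$ is planar, $h$ is axially symmetric, their common degree is large, and $b>0$ is very small. The term $bh$ removes the critical axis of $q$ and dominates in a thin cone around it. As $b$ increases, the boundary of this cone crosses the first nodal cone of $h$, and the velocity of $b$ changes sign twice. Meanwhile the growth rate of the coefficient of $q$ keeps moving in one direction. The result is an orbit along which the degree changes the wrong way. We realize this orbit by a fixed point argument. At its two ends the polynomials have an isolated critical point, and this forces convergence to homogeneous solutions.

Treating $\log|x|$ as time in an elliptic equation is in the spirit of Kirchg\"assner's reduction \cite{Kirchgassner1982}. Following the projection onto harmonic polynomials across scales is a method of Andersson, Shahgholian, and Weiss \cite{AnderssonShahgholianWeiss2012} for free boundary problems. For other recent perturbation arguments at $p=2$, see \cite{ArroyoCalderParviainen2026,LeeLee2026}.

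To state the consequences for monotonicity formulas, consider the class of nonzero entire $p$-harmonic functions that vanish at the origin. We call a real functional $\mathcal I$ on this class a \emph{frequency} if it has three properties. It is unchanged when the function is multiplied by a positive constant, it equals $k$ on homogeneous solutions of degree $k$, and it is continuous at homogeneous solutions with respect to $C^1_{\mathrm{loc}}$ convergence. We put $\mathcal I(u,r)=\mathcal I(u(r\,\cdot))$. We also let $H_s(u,r)$ be the $L^s$ norm of $u(r\,\cdot)$ on the unit sphere. For harmonic functions, Almgren's theorem says precisely that $\log H_2$ is convex in $\log r$, which is Hadamard's three spheres theorem. The last assertion below concerns formulas of the type introduced by Weiss \cite{Weiss1999}.

\begin{corollary}\label{cor:failure}
Let $n\ge3$ and $0<|p-2|<\delta$, and let $u$ be the function in Theorem~\ref{thm:entire}.
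\begin{enumerate}
\item[(i)] There is no frequency $\mathcal I$ for which $r\mapsto\mathcal I(u,r)$ is nondecreasing.
\item[(ii)] For each $s\in[1,\infty]$ and each $C_0<\infty$, the inequality
\begin{equation}\label{eq:hadamard}
 H_s(u,\sqrt{r_1r_2})^2\le C_0\,H_s(u,r_1)\,H_s(u,r_2)
\end{equation}
fails for some $r_1,r_2>0$.
\item[(iii)] For every $k\in(k_\infty,k_0)$ there is $C_k$ such that $|u(x)|\le C_k|x|^k$ in $\R^n$. If a functional $\mathcal W$ is continuous at the zero function with respect to $C^1_{\mathrm{loc}}$ convergence and $r\mapsto\mathcal W(r^{-k}u(r\,\cdot))$ is monotone, then this function of $r$ is constant, although $u$ is not homogeneous.
\end{enumerate}
\end{corollary}

Section~\ref{sec:field} analyzes the vector field. In Section~\ref{sec:entire} we pass from its orbit to an entire solution, and Section~\ref{sec:failure} contains the proof of the corollary. Three routine computations are collected in the Appendix.

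\section{The first variation in a plane of harmonic polynomials}\label{sec:field}

A $p$-harmonic function remains $p$-harmonic when dummy variables are added, so we work in $\R^3$. Write $x=(\rho\cos\phi,\rho\sin\phi,x_3)$. Points of $\Sph$ are denoted by $\omega$, the polar angle by $\theta$, and the mean value over $\Sph$ by $\fint$. For an integer $m\ge5$ put
\[
 q=\rho^m\cos m\phi,\qquad h=|x|^mP_m(x_3/|x|),\qquad E=\operatorname{span}\{q,h\},
\]
where $P_m$ is the Legendre polynomial. Both polynomials are harmonic, $\fint qh=0$, and $\fint h^2=1/(2m+1)$. Let $\Pi$ be the orthogonal projection of $L^2(\Sph)$ onto $E$. For $w\in E$ define
\begin{equation}\label{eq:field}
 N(w)=\frac{\Pi(\Dinf w)}{2m+1},\qquad\text{where}\quad
 \Dinf w=\frac{\langle D^2w\,\nabla w,\nabla w\rangle}{|\nabla w|^2}
\end{equation}
and $\Dinf w=0$ at critical points. The field $N$ is homogeneous of degree one, and it is continuous by dominated convergence. For $b>0$ we define $\alpha(b)$ and $\beta(b)$ by
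\begin{equation}\label{eq:alpha-beta}
 N(q+bh)=\alpha(b)\,q+b\,\beta(b)\,h.
\end{equation}
In this section, constants are independent of $m$ and $b$, and $o(1)$ refers to $m\to\infty$.

For $w,\psi\in E$ with $w\ne0$, an integration by parts (see the Appendix) gives
\begin{equation}\label{eq:ibp}
 \fint\psi\,\Dinf w=m(m-1)\fint\psi w+\fint B(\nabla\psi,\nabla w)\log|\nabla w|,
\end{equation}
where
\[
 B(V,W)=\Big(2+\frac1m\Big)\langle\omega,V\rangle\langle\omega,W\rangle-\langle V,W\rangle.
\]
On $\Sph$ we abbreviate $\xi=\nabla q$, $\zeta=\nabla h$ and $\nu=\xi/|\xi|$. A prime denotes the derivative in $\theta$, while $h_\rho$ and $h_3$ are the partial derivatives of $h$ in $\rho$ and $x_3$. The lengths
\[
 |\xi|=m\sin^{m-1}\theta,\qquad |\zeta|=\big(m^2h^2+(h')^2\big)^{1/2}
\]
do not depend on $\phi$, and
\begin{equation}\label{eq:angular}
\begin{gathered}
 \langle\nu,\zeta\rangle=h_\rho\cos m\phi,\qquad
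 B(\nu,\zeta)=\big((2m+1)\rho h-h_\rho\big)\cos m\phi,\\
 B(\nu,\nu)=\Big(2+\frac1m\Big)\rho^2\cos^2m\phi-1.
\end{gathered}
\end{equation}
The following mean values are computed in the Appendix:
\begin{equation}\label{eq:moments}
\begin{gathered}
 \fint|\zeta|^2=m,\qquad \fint B(\nu,\zeta)\langle\nu,\zeta\rangle=0,\\
 \fint B(\nu,\nu)\Big(\frac{|\zeta|^2}{2}-\langle\nu,\zeta\rangle^2\Big)=-\frac{3m}{16}+o(m).
\end{gathered}
\end{equation}

We use some classical properties of Legendre polynomials. The equation
$h''+\cot\theta\,h'+m(m+1)h=0$ shows that $h$ and $h'$ have no common zero, and that $(h')^2+m(m+1)h^2$ decreases on $[0,\pi/2]$. Hence $|h|\le1$ and $0<|\zeta|^2\le m(m+1)$. We also have
\begin{equation}\label{eq:h3}
 h_3=mh\cos\theta-h'\sin\theta=mP_{m-1}(\cos\theta).
\end{equation}
By Bernstein's inequality and the Mehler--Heine formula \cite[Theorems 7.3.3 and 8.1.1]{Szego1975},
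\begin{equation}\label{eq:legendre}
 h(\theta)^2\le\frac1{m\sin\theta},\qquad
 h(s/m)\to J_0(s),\qquad \frac{h'(s/m)}{m}\to-J_1(s),
\end{equation}
locally uniformly in $s$. The Bessel functions $J_0$ and $J_1$ have no common zero. The only zero of $J_0$ in $[0,5]$ is $j=2.40\ldots$, and both functions are positive on $(0,j)$.

The first lemma locates the cone in which $bh$ dominates $q$. The next two compute the coefficients in \eqref{eq:alpha-beta}.

\begin{lemma}[The transition angle]\label{lem:angle}
Let $m$ be large and put $\sigma(\theta)=|\xi|/|\zeta|$. Then
\begin{equation}\label{eq:sigma}
 (\log\sigma)'\ge(m-2)\cot\theta\qquad\text{on }(0,\pi/4].
\end{equation}
The function $h_3$ has exactly one zero $\theta_*$ in $(0,4/m]$, and $m\theta_*\to j$. The numbers
\[
 b_1=\sigma(1/m),\qquad b_2=\tfrac12\sigma(\theta_*),\qquad
 b_3=2\sigma(\theta_*),\qquad b_4=\sigma(4/m)
\]
satisfy $b_1<b_2<b_3<b_4\le C(4/m)^{m-1}$. For each $b\in(0,b_4]$ there is exactly one $\theta_b\in(0,\pi/2]$ with $\sigma(\theta_b)=b$, and $\theta_b\le4/m$. If moreover $b\ne\sigma(\theta_*)$, then the origin is the only critical point of $q+bh$.
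\end{lemma}

\begin{proof}
The Legendre equation gives
\begin{equation}\label{eq:logzeta}
 (\log|\zeta|)'=-\frac{mhh'+\cot\theta\,(h')^2}{|\zeta|^2},
\end{equation}
which is at most $1/2$ on $(0,\pi/2]$. Since $(\log|\xi|)'=(m-1)\cot\theta$, this proves \eqref{eq:sigma}. The statement about $\theta_*$ follows from \eqref{eq:h3} and from \eqref{eq:legendre} for $P_{m-1}$, because $j$ is a simple zero. As $1<j<4$, integration of \eqref{eq:sigma} shows that $\sigma(\theta_*)/b_1$ and $b_4/\sigma(\theta_*)$ tend to infinity. By \eqref{eq:legendre}, $|\zeta|/m$ is bounded away from zero on $[0,4/m]$, which gives the bound for $b_4$. On $[\pi/4,\pi/2]$ we have $\sigma\ge2^{-m/2}>b_4$. Together with \eqref{eq:sigma}, this proves the statement about $\theta_b$.

At a critical point of $q+bh$ on $\Sph$ we have $h_3=0$ and $\sigma=b$. Both conditions are preserved by $\theta\mapsto\pi-\theta$. They therefore force $\theta_b=\theta_*$.
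\end{proof}

\begin{lemma}[The planar coefficient]\label{lem:alpha}
There are numbers $\gamma_m\in(0,m]$ such that, uniformly for $b\in(0,b_4]$,
\[
 \alpha(b)=\frac{m-1}2-(1+o(1))\,\gamma_m b^2.
\]
\end{lemma}

\begin{proof}
We have $\Dinf q=m(m-1)q/\rho^2$ and $2m\fint\rho^{2m-2}=(2m+1)\fint\rho^{2m}$. Hence $N(q)=\frac{m-1}2q$. Put $\kappa_m=(2m+1)\fint q^2$. Then $\kappa_m\ge1/2$, because $\fint\rho^{2m}\ge1/(m+1)$.

Apply \eqref{eq:ibp} with $\psi=q$ to $w=q+bh$ and to $w=q$, and subtract. The function $B(\xi,\zeta)\log|\xi|$ has mean zero by \eqref{eq:angular}. With $Z=b\zeta/|\xi|$ we obtain
\[
 \kappa_m\Big(\alpha(b)-\frac{m-1}2\Big)=\fint|\xi|^2B(\nu,\nu+Z)\log|\nu+Z|.
\]
For all $Z\in\R^3$,
\begin{align*}
 B(\nu,\nu+Z)\log|\nu+Z|
 &=B(\nu,\nu)\langle\nu,Z\rangle
 +B(\nu,\nu)\Big(\frac{|Z|^2}2-\langle\nu,Z\rangle^2\Big)\\
 &\quad+B(\nu,Z)\langle\nu,Z\rangle+O\big(|Z|^2\min\{1,|Z|\}\big).
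\end{align*}
For $|Z|\le1/2$ this is Taylor's formula. For $|Z|\ge1/2$ every term is $O(|Z|^2)$, since $t\log t$ is bounded near zero. The first term on the right is odd in $\cos m\phi$ and contributes nothing. By \eqref{eq:moments},
\begin{equation}\label{eq:alpha-error}
 \frac{\kappa_m}{b^2}\Big(\alpha(b)-\frac{m-1}2\Big)
 =-\frac{3m}{16}+o(m)+O\Big(\fint|\zeta|^2\min\{1,b_4/\sigma\}\Big).
\end{equation}

It remains to show that the last term is $o(m)$. Fix a small $\rho_0>0$. On $\{\rho\ge\rho_0\}$ we have $b_4/\sigma\le C(4/(m\rho_0))^{m-1}\to0$, so this set contributes $o(m)$. Choose a smooth function $0\le\chi\le1$ on $\Sph$ which equals one on $\{\rho\le\rho_0\}$ and vanishes on $\{\rho\ge2\rho_0\}$. Integration by parts and Bernstein's inequality give
\[
 \fint\chi|\zeta|^2=m(2m+1)\fint\chi h^2+\frac12\fint h^2\Delta_{\Sph}\chi
 \le C\rho_0m+o(m).
\]
Since $\rho_0$ is arbitrary, \eqref{eq:alpha-error} proves the lemma with $\gamma_m=3m/(16\kappa_m)$.
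\end{proof}

\begin{lemma}[The axial coefficient]\label{lem:beta}
Uniformly for $b\in(0,b_4]$,
\[
 \beta(b)=\frac{m-1}2\big(1-h(\theta_b)^2\cos\theta_b\big)
 +\int_0^{m\theta_b}\Big(\frac{J_0J_1^3}{J_0^2+J_1^2}+\frac{sJ_1^2}2\Big)\dd s+o(1).
\]
\end{lemma}

\begin{proof}
Put $K=\max\{|\xi|,b|\zeta|\}$. This is a positive Lipschitz function of $\theta$, even across the equator. On the upper hemisphere it equals $b|\zeta|$ for $\theta\le\theta_b$ and $|\xi|$ for $\theta\ge\theta_b$. Since $B(\zeta,\xi)\log K$ has mean zero, \eqref{eq:ibp} with $\psi=h$ gives
\begin{equation}\label{eq:beta-split}
 \beta(b)=\frac{m(m-1)}{2m+1}+\fint B(\zeta,\zeta)\log K+\fint R,
 \qquad R=\frac{B(\zeta,\xi+b\zeta)}{b}\log\frac{|\xi+b\zeta|}K.
\end{equation}

We have $B(\zeta,\zeta)=-\diver_{\Sph}(h\nabla_{\Sph}h)$, and hence
\[
 \fint B(\zeta,\zeta)\log K
 =\int_0^{\theta_b}hh'(\log|\zeta|)'\sin\theta\dd\theta
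 +(m-1)\int_{\theta_b}^{\pi/2}hh'\cos\theta\dd\theta.
\]
In the first integral we insert \eqref{eq:logzeta}, substitute $\theta=s/m$, and use \eqref{eq:legendre}. It equals
\[
 -\int_0^{\theta_b}\frac{h(h')^3\cos\theta}{|\zeta|^2}\dd\theta+O(1/m)
 =\int_0^{m\theta_b}\frac{J_0J_1^3}{J_0^2+J_1^2}\dd s+o(1).
\]
After an integration by parts, the second term becomes
\[
 \frac{m-1}2\Big(\int_{\theta_b}^{\pi/2}h^2\sin\theta\dd\theta-h(\theta_b)^2\cos\theta_b\Big)
 =\frac{m-1}2\Big(\frac1{2m+1}-h(\theta_b)^2\cos\theta_b\Big)+O(1/m).
\]
Note that $\frac{m(m-1)}{2m+1}+\frac{m-1}{2(2m+1)}=\frac{m-1}2$.

We turn to the last term in \eqref{eq:beta-split}. Let $y=b/\sigma$, $e=\zeta/|\zeta|$ and $R_0=B(\nu,\zeta)\langle\nu,\zeta\rangle$. Taylor's formula and the boundedness of $t\log t$ near zero give
\begin{align*}
 R&=\frac{|\zeta|^2}yB(e,\nu+ye)\log|\nu+ye|=R_0+O(m^2y)&&\text{if }y\le1,\\
 R&=|\zeta|^2B(e,e+\nu/y)\log|e+\nu/y|=O(m^2/y)&&\text{if }y>1.
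\end{align*}
Put $\rho_b=\sin\theta_b\le4/m$. By \eqref{eq:sigma} and the bound $\sigma\ge2^{-m/2}$ on $[\pi/4,\pi/2]$,
\[
 \fint\min\{y,1/y\}\le\sqrt2\int_0^\infty\min\Big\{\frac\rho{\rho_b},\frac{\rho_b}\rho\Big\}^{m-2}\rho\dd\rho
 +2^{m/2}b_4=O(m^{-3}).
\]
The mean of $R_0$ is zero by \eqref{eq:moments}. Its integral over $\{y\le1\}$ is therefore minus its integral over the two polar caps, and \eqref{eq:angular} yields
\[
 \fint R=\frac12\int_0^{\theta_b}\big(h_\rho^2-(2m+1)\rho hh_\rho\big)\sin\theta\dd\theta+O(1/m).
\]
Here $h_\rho=mh\sin\theta+h'\cos\theta$. At $\theta=s/m$ we thus have $h_\rho/m\to-J_1(s)$ and $(2m+1)\rho hh_\rho=O(m)$. It follows that $\fint R=\frac12\int_0^{m\theta_b}sJ_1^2\dd s+o(1)$.
\end{proof}

\begin{proposition}\label{prop:field}
Let $m$ be sufficiently large, and put $I_-=[b_1,b_2]$ and $I_+=[b_3,b_4]$. Then the following hold.
\begin{enumerate}
\item[(a)] The function $\beta-\alpha$ is negative at $b_1$ and $b_4$, and positive on $[b_2,b_3]$.
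\item[(b)] $\min_{I_-}\alpha>\max_{I_+}\alpha$.
\item[(c)] If $b\in I_-\cup I_+$, then $\nabla(q+bh)\ne0$ outside the origin.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma~\ref{lem:alpha} and the bound for $b_4$ give $\alpha=\frac{m-1}2+o(1)$ on $(0,b_4]$. Since $J_0(1)\ne0$ and $J_0(4)\ne0$, Lemma~\ref{lem:beta} shows that $\beta-\alpha\to-\infty$ at $b_1$ and at $b_4$.

Let $b\in[b_2,b_3]$. By \eqref{eq:sigma}, $|\theta_b-\theta_*|\le C/m^2$. By \eqref{eq:h3}, $h(\theta_*)=h'(\theta_*)\tan\theta_*/m=O(1/m)$. Therefore $h(\theta_b)=O(1/m)$ and $m\theta_b\to j$, so that
\[
 \beta(b)-\alpha(b)\longrightarrow\int_0^j\Big(\frac{J_0J_1^3}{J_0^2+J_1^2}+\frac{sJ_1^2}2\Big)\dd s>0
\]
uniformly on $[b_2,b_3]$. This proves (a).

For large $m$, Lemma~\ref{lem:alpha} gives $\alpha\ge\frac{m-1}2-2\gamma_mb_2^2$ on $I_-$ and $\alpha\le\frac{m-1}2-\frac12\gamma_mb_3^2$ on $I_+$. As $b_3=4b_2$, this proves (b). Part (c) is contained in Lemma~\ref{lem:angle}.
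\end{proof}

\section{The reduction and the entire solution}\label{sec:entire}

We now fix $m$ as in Proposition~\ref{prop:field} and put $\eps=p-2$. From here on, constants may depend on $m$ but not on $\eps$, the number $|\eps|\le1/2$ is sufficiently small, and $o(1)$ refers to $\eps\to0$.

Recall that $p$-harmonic functions are smooth away from their critical points, and that locally uniform limits of $p$-harmonic functions are $p$-harmonic. Moreover, there are $\gamma>0$ and $C$, independent of $p\in[3/2,5/2]$, such that
\begin{equation}\label{eq:C1gamma}
 \|u\|_{C^{1,\gamma}(B_{1/2})}\le C\|u\|_{L^\infty(B_1)}
\end{equation}
whenever $u$ is $p$-harmonic in $B_1\subset\R^3$, see \cite[Lemma~2.5]{DanielliPetrosyan2006}.

To a function $v$ on $\R\times\Sph$ we associate the function
\[
 u(e^t\omega)=e^{mt}v(t,\omega)
\]
on $\R^3\setminus\{0\}$. The operators $\sD v=|x|^{1-m}\nabla u$ and $\sD^2v=|x|^{2-m}D^2u$ commute with translations in $t$. So do
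\[
 Lv=|x|^{2-m}\Delta u=v_{tt}+(2m+1)v_t+\Delta_{\Sph}v+m(m+1)v,
 \qquad F(v)=|x|^{2-m}\Dinf u.
\]
Elements of $E$ are regarded as functions that do not depend on $t$.

We call a function \emph{symmetric} if it is invariant under $\phi\mapsto-\phi$ and $\phi\mapsto\phi+2\pi/m$. The symmetric spherical harmonics of degree $m$ are exactly the elements of $E$. Let $Y$ be the space of symmetric functions in $L^2(\R\times\Sph,e^{-|t|}\dd t\dd S)$, and let $X$ be the corresponding Sobolev space of order two. The map $F$ preserves symmetry, and $\|F(v)\|_Y\le C\|v\|_X$. In the Appendix we show that for each $f\in Y$ there is a unique $Tf\in X$ with $LTf=f$ and $\Pi(Tf)(0)=0$, and that
\begin{equation}\label{eq:linear}
 \|Tf\|_X\le C\|f\|_Y.
\end{equation}

We say that $v\in X$ is \emph{admissible} if the associated function $u$ is $p$-harmonic in $\R^3\setminus\{0\}$. Translates in $t$ and constant multiples of admissible functions are admissible. For such a function, $\Delta u+\eps\Dinf u=0$ where $\nabla u\ne0$, and $D^2u=0$ almost everywhere on $\{\nabla u=0\}$. Hence $Lv=-\eps F(v)$, that is,
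\begin{equation}\label{eq:fixed}
 v=\Pi v(0)-\eps\,TF(v).
\end{equation}

\begin{lemma}[Existence]\label{lem:existence}
For every $w_0\in E$ there is an admissible $v$ with $\Pi v(0)=w_0$.
\end{lemma}

\begin{proof}
For $\eta>0$ define
\[
 F_\eta(v)=\frac{\langle\sD^2v\,\nabla u,\nabla u\rangle}{|\nabla u|^2+\eta}.
\]
Then $\|F_\eta(v)\|_Y\le C\|v\|_X$, with $C$ independent of $\eta$. By \eqref{eq:linear}, the map $v\mapsto w_0-\eps TF_\eta(v)$ sends the ball $\{\|v-w_0\|_X\le\|w_0\|_X\}$ into itself. It is weakly continuous on this ball. Indeed, if $v_i\rightharpoonup v$ in $X$, then the bounded matrices $\nabla u_i\otimes\nabla u_i/(|\nabla u_i|^2+\eta)$ converge locally in measure by Rellich's theorem, while $\sD^2v_i$ converges weakly. The Schauder--Tychonoff theorem gives a fixed point $v_\eta$.

The associated function $u_\eta$ lies in $W^{2,2}_{\mathrm{loc}}(\R^3\setminus\{0\})$, and by the chain rule it satisfies
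\[
 \diver\big((|\nabla u_\eta|^2+\eta)^{\eps/2}\nabla u_\eta\big)=0
\]
there in the sense of distributions. Along a sequence $\eta\to0$ we have $v_\eta\rightharpoonup v$ in $X$ and $\nabla u_\eta\to\nabla u$ in $L^4_{\mathrm{loc}}(\R^3\setminus\{0\})$. Thus $v$ is admissible and $\Pi v(0)=w_0$.
\end{proof}

\begin{lemma}[The reduced equation]\label{lem:reduced}
Let $v$ be admissible and put $w(t)=\Pi v(t)$. Then $w\in C^1(\R;E)$ and
\begin{align}
 \|v(t+\cdot)-w(t)\|_X&\le C|\eps|\,|w(t)|,\label{eq:cone}\\
 \Big|\frac{dw}{dt}(t)+\eps N(w(t))\Big|&\le o(1)\,|\eps|\,|w(t)|,\label{eq:ode}
\end{align}
uniformly in $v$ and $t\in\R$.
\end{lemma}

\begin{proof}
The function $w$ lies in $W^{2,2}_{\mathrm{loc}}(\R;E)$ and is therefore $C^1$. By translation we may take $t=0$. Formulas \eqref{eq:linear} and \eqref{eq:fixed} give $\|v-w(0)\|_X\le C|\eps|\|v\|_X$, and \eqref{eq:cone} follows by absorption.

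Applying $\Pi$ to the equation gives $w_{tt}+(2m+1)w_t=-\eps\Pi F(v)$. Since $w_t\in Y$,
\[
 w_t(0)=-\eps\int_0^\infty e^{-(2m+1)s}\,\Pi F(v)(-s)\dd s.
\]
If $v$ is replaced by $w(0)$ on the right, the integral becomes $N(w(0))$. Hence
\[
 |w_t(0)+\eps N(w(0))|\le C|\eps|\,\|F(v)-F(w(0))\|_Y.
\]
By homogeneity, \eqref{eq:cone}, and compactness of the unit circle of $E$, it is enough to show that $F\colon X\to Y$ is continuous at every $w_0\in E\setminus\{0\}$. Let $\nu[v]=\sD v/|\sD v|$, with value zero where $\sD v=0$. For any $v,\tilde v\in X$,
\begin{equation}\label{eq:difference}
 |F(v)-F(\tilde v)|\le|\sD^2(v-\tilde v)|+2\,|\sD^2\tilde v|\,\big|\nu[v]-\nu[\tilde v]\big|.
\end{equation}
Take $\tilde v=w_0$. Then $\sD^2w_0$ is bounded and $\sD w_0\ne0$ almost everywhere. By dominated convergence, the right side tends to zero in $Y$ as $v\to w_0$ in $X$.
\end{proof}

The map $F$ is singular at critical points, and we do not claim uniqueness in Lemma~\ref{lem:existence} in general. It does hold along polynomials with an isolated critical point.

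\begin{lemma}[Uniqueness]\label{lem:unique}
Let $\tilde v$ be admissible, and suppose that for every $t\in\R$
\begin{equation}\label{eq:regular}
 \Pi\tilde v(t)=\tilde a(t)\big(q+\tilde b(t)h\big),\qquad \tilde a(t)>0,\quad \tilde b(t)\in I_-\cup I_+.
\end{equation}
Then $\sD\tilde v$ vanishes nowhere, and every admissible $v$ with $\Pi v(0)=\Pi\tilde v(0)$ equals $\tilde v$.
\end{lemma}

\begin{proof}
Fix $t$, and let $\hat u$ be associated with $\tilde v(t+\cdot)/\tilde a(t)$. By \eqref{eq:cone} and the embedding $W^{2,2}\subset L^\infty$ in three dimensions,
\[
 |\hat u-q-\tilde b(t)h|\le C|\eps|\qquad\text{on }\{1/4\le|x|\le4\}.
\]
By \eqref{eq:C1gamma} and interpolation, $\hat u$ is bounded in $C^{1,\gamma}$ on $\{1/2\le|x|\le2\}$, and its distance from $q+\tilde b(t)h$ in $C^1$ is $o(1)$ there. Proposition~\ref{prop:field}(c) now bounds $|\nabla\hat u|$ from below on this annulus. The equation $\Delta\hat u+\eps\Dinf\hat u=0$ is then a linear uniformly elliptic equation with H\"older coefficients, and the Schauder estimate bounds $D^2\hat u$ on $\Sph$. All these bounds are independent of $t$ and $\eps$. Thus $\sD\tilde v\ne0$ and $|\sD^2\tilde v|\le C|\sD\tilde v|$ everywhere.

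Since $|\nu[v]-\nu[\tilde v]|\le2|\sD(v-\tilde v)|/|\sD\tilde v|$, inequality \eqref{eq:difference} gives $\|F(v)-F(\tilde v)\|_Y\le C\|v-\tilde v\|_X$. By \eqref{eq:fixed} we conclude that $\|v-\tilde v\|_X\le C|\eps|\|v-\tilde v\|_X$, so $v=\tilde v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entire}]
Let $\eps\ne0$. By Lemma~\ref{lem:existence} there is an admissible $v$ with $\Pi v(0)=q+b_2h$. Write
\[
 \Pi v(t)=a(t)\big(q+b(t)h\big),\qquad \tau=-\eps t.
\]
As long as $a>0$ and $b\in[b_1,b_4]$, formulas \eqref{eq:alpha-beta} and \eqref{eq:ode} give
\begin{equation}\label{eq:ab}
 \frac{d\log a}{d\tau}=\alpha(b)+o(1),\qquad
 \frac{db}{d\tau}=b\big(\beta(b)-\alpha(b)\big)+o(1).
\end{equation}
By Proposition~\ref{prop:field}(a), $db/d\tau$ is negative whenever $b=b_1$ or $b=b_4$, and it is bounded below by a positive constant whenever $b\in[b_2,b_3]$. The first equation prevents $a$ from reaching zero. Hence \eqref{eq:ab} holds on the whole line, and
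\begin{equation}\label{eq:ends}
 b\in I_-\quad\text{for }\tau\le0,\qquad b\in I_+\quad\text{for all large }\tau.
\end{equation}
We may also assume that $|d\log a/dt|\le1/2$.

We next prove convergence as $\tau\to+\infty$. The functions $v^t=v(t+\cdot)/a(t)$ are bounded in $X$ by \eqref{eq:cone}. Let $t_i$ be any sequence with $-\eps t_i\to+\infty$. A subsequence of $v^{t_i}$ converges weakly in $X$, and hence locally uniformly, to an admissible function $\tilde v$. By \eqref{eq:ends} and the bound for $d\log a/dt$, the limit satisfies \eqref{eq:regular} with
\[
 \tilde a(0)=1,\qquad \tilde b(s)=\lim_{i\to\infty}b(t_i+s)\in I_+.
\]
Every accumulation point $b_+$ of $b$ as $\tau\to+\infty$ equals $\tilde b(0)$ for such a limit. If $b(t_0)=b_+$ for some $t_0\in\R$, then Lemma~\ref{lem:unique} gives $v^{t_0}=\tilde v$. This would confine $b$ to $I_+$, contrary to \eqref{eq:ends}. Thus $b$ never takes the value of any of these accumulation points. If its lower and upper limits were different, each value between them would be an accumulation point that is attained. Consequently $b$ converges to some $b_+\in I_+$.

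It follows that $\tilde b\equiv b_+$ for every subsequential limit. By Lemma~\ref{lem:unique} there is only one such limit $v_+$, and it satisfies $v_+(s+\cdot)=\tilde a(s)v_+$ for all $s$. Hence $\tilde a$ is an exponential, and the function associated with $v_+$ is homogeneous. It has no critical point in $\R^3\setminus\{0\}$, again by Lemma~\ref{lem:unique}. The same argument as $\tau\to-\infty$ gives $b_-\in I_-$ and a homogeneous limit $v_-$. By \eqref{eq:ab}, the two degrees are
\[
 k_\pm=m-\eps\big(\alpha(b_\pm)+o(1)\big).
\]
If $\eps>0$, then $|x|\to0$ corresponds to $\tau\to+\infty$, and we set $(k_0,k_\infty)=(k_+,k_-)$. If $\eps<0$, we set $(k_0,k_\infty)=(k_-,k_+)$. In both cases Proposition~\ref{prop:field}(b) gives
\[
 k_0-k_\infty=|\eps|\big(\alpha(b_-)-\alpha(b_+)+o(1)\big)\ge c|\eps|.
\]

It remains to fill in the origin. Let $u^t$ be associated with $v^t$, so that $u^t$ is a positive multiple of $u(e^t\,\cdot)$. From \eqref{eq:cone}, \eqref{eq:C1gamma}, and $|d\log a/dt|\le1/2$ we get
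\[
 |u^t(x)|+|x|\,|\nabla u^t(x)|\le C|x|^{m-1/2}\qquad\text{for }0<|x|\le1,
\]
uniformly in $t$. Therefore $u^t$, extended by $u^t(0)=0$, is of class $C^1$. Its flux is bounded near the origin and divergence free elsewhere, so a cutoff argument gives \eqref{eq:weak} in all of $\R^3$. The same bound shows that the convergence of $u^t$ as $t\to\pm\infty$ is locally uniform in $\R^3$. By \eqref{eq:C1gamma} it holds in $C^1_{\mathrm{loc}}(\R^3)$. Dividing by $M(u^t,1)$ gives \eqref{eq:limits}. For $n>3$ we let the three functions be independent of $x_4,\dots,x_n$.
\end{proof}

\begin{remark}
Every sufficiently large $m$ can be used, with $\delta$ and $c$ depending on $m$, and then $k_0$ and $k_\infty$ tend to $m$ as $p\to2$. The proof gives no explicit value of $\delta$, and it says nothing about exponents far from $2$. The function $u$ vanishes to finite order, so the unique continuation problem itself remains open.
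\end{remark}

\section{Failure of the monotonicity formulas}\label{sec:failure}

We deduce Corollary~\ref{cor:failure} from the two limits in \eqref{eq:limits}. The first step is to identify $k_0$ and $k_\infty$ with the orders of vanishing and of growth.

\begin{lemma}\label{lem:orders}
Let $u$ be the function in Theorem~\ref{thm:entire}. Then $M(u,2r)/M(u,r)$ is bounded on $(0,\infty)$, and
\[
 \lim_{r\to0}\frac{\log M(u,r)}{\log r}=k_0,\qquad
 \lim_{r\to\infty}\frac{\log M(u,r)}{\log r}=k_\infty.
\]
\end{lemma}

\begin{proof}
The ratio $M(u,2r)/M(u,r)$ is continuous. By \eqref{eq:limits} it tends to $2^{k_0}$ as $r\to0$ and to $2^{k_\infty}$ as $r\to\infty$, so it is bounded. Summing its logarithm over dyadic radii gives the two limits along $r=2^i$. The general case follows because $M(u,r)$ is nondecreasing.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:failure}]
For any frequency $\mathcal I$, the limits \eqref{eq:limits} give
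\[
 \lim_{r\to0}\mathcal I(u,r)=\mathcal I(U_0)=k_0>k_\infty=\mathcal I(U_\infty)=\lim_{r\to\infty}\mathcal I(u,r).
\]
This proves (i).

Take $r_1=1/r$ and $r_2=r$ in \eqref{eq:hadamard}. The left side is $H_s(u,1)^2$, which is positive by the maximum principle. By Lemma~\ref{lem:orders}, the right side is at most
\[
 CM(u,1/r)M(u,r)=r^{k_\infty-k_0+o(1)}\qquad\text{as }r\to\infty,
\]
and this tends to zero. This proves (ii).

Finally, let $k_\infty<k<k_0$. Lemma~\ref{lem:orders} shows that $r^{-k}M(u,r)\to0$ both as $r\to0$ and as $r\to\infty$. In particular, $r^{-k}M(u,r)$ is bounded. By \eqref{eq:limits}, $r^{-k}u(r\,\cdot)\to0$ in $C^1_{\mathrm{loc}}$ at both ends. A monotone function of $r$ with the same limit $\mathcal W(0)$ at both ends is constant. Since $k_0\ne k_\infty$, the function $u$ is not homogeneous.
\end{proof}

\begin{remark}
The usual correction factor does not restore monotonicity. Suppose that $e^{Ar^\gamma}\mathcal I(\,\cdot\,,r)$ were nondecreasing on $(0,1)$ for all solutions, with $A$ and $\gamma>0$ depending only on $n$, $p$, and a bound for the doubling ratios. Applying this to $u(R\,\cdot)$ and letting $R\to\infty$ would show that $\mathcal I(u,r)$ is nondecreasing, contrary to (i).
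\end{remark}

\begin{remark}\label{rem:plane}
When $n=2$, the limits \eqref{eq:limits} force $k_0\le k_\infty$. A nonconstant homogeneous entire solution in the plane has no critical point outside the origin, and its degree is an increasing function of the winding number of its complex gradient \cite{Aronsson1986,IwaniecManfredi1989}. The complex gradient of $u$ is quasiregular \cite{Manfredi1988}, so its winding number on a small circle is at most that on a large one. Thus three is the smallest dimension in which Theorem~\ref{thm:entire} can hold.
\end{remark}

\appendix
\section*{Appendix}

We first prove \eqref{eq:ibp}. Since $|\nabla w|$ is homogeneous of degree $m-1$, at noncritical points of $\Sph$ we have
\[
 \Dinf w=\langle\nabla w,\nabla\log|\nabla w|\rangle
 =m(m-1)w+\langle\nabla_{\Sph}w,\nabla_{\Sph}\log|\nabla w|\rangle.
\]
Moreover, $\langle\omega,\nabla w\rangle=mw$ and $\Delta_{\Sph}w=-m(m+1)w$, so that
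\[
 -\diver_{\Sph}(\psi\nabla_{\Sph}w)=m(m+1)\psi w-\langle\nabla_{\Sph}\psi,\nabla_{\Sph}w\rangle
 =B(\nabla\psi,\nabla w).
\]
Multiply this identity by $\frac12\log(|\nabla w|^2+\eta)$, integrate by parts, and let $\eta\to0$. Dominated convergence applies, because $\nabla w\ne0$ almost everywhere and both $|\nabla w|\,|\nabla\log(|\nabla w|^2+\eta)|$ and $|\nabla w|\,|\log(|\nabla w|^2+\eta)|$ are bounded on $\Sph$ uniformly for $0<\eta\le1$.

Next we verify \eqref{eq:moments}. We have $\fint P_l(x_3)^2=1/(2l+1)$, and hence $\fint|\zeta|^2=m(2m+1)\fint h^2=m$. The recurrence $(2m-1)x_3P_{m-1}=mP_m+(m-1)P_{m-2}$, together with \eqref{eq:h3} and Euler's identity, gives on $\Sph$
\[
 \rho h_\rho=mh-x_3h_3=\frac{m(m-1)}{2m-1}(P_m-P_{m-2}).
\]
By orthogonality,
\[
 (2m+1)\fint\rho hh_\rho=\frac{m(m-1)}{2m-1},\qquad
 \fint h_\rho^2=m-\fint h_3^2=\frac{m(m-1)}{2m-1}.
\]
In view of \eqref{eq:angular}, this is the second identity in \eqref{eq:moments}. The same formulas give
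\[
 \fint\rho^2h_\rho^2=\frac m4+O(1),\qquad
 \fint\rho^2h_3^2=\fint h_3^2-\fint(x_3h_3)^2=\frac m4+O(1).
\]
The means of $\cos^2m\phi$ and $\cos^4m\phi$ are $1/2$ and $3/8$. The third mean value in \eqref{eq:moments} is therefore
\[
 \Big(2+\frac1m\Big)\fint\rho^2\Big(\frac{|\zeta|^2}4-\frac{3h_\rho^2}8\Big)-\frac12\fint h_3^2
 =2\Big(\frac m8-\frac{3m}{32}\Big)-\frac m4+O(1)=-\frac{3m}{16}+O(1).
\]

Finally, we construct the operator $T$. On spherical harmonics of degree $l$,
\[
 L=(\partial_t-(l-m))(\partial_t+l+m+1).
\]
Let $\|\cdot\|$ be the norm of $L^2(\R,e^{-|t|}\dd t)$. For real $\mu$ with $|\mu|\ge1$, the function $e^{\mu t}$ is not in this space. The operator $\partial_t-\mu$ is inverted by convolution with a one-sided exponential, and by Young's inequality the inverse has norm at most $1/(|\mu|-1/2)$. For $l\ne m$, the equation $Lv_l=f_l$ thus has exactly one solution, and
\[
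 (1+l)^2\|v_l\|+(1+l)\|\partial_tv_l\|+\|\partial_t^2v_l\|\le C\|f_l\|,
\]
with $C$ depending only on $m$. For $l=m$ the equation determines $g=\partial_tv_m=(\partial_t+2m+1)^{-1}f_m$. By symmetry $v_m=\Pi v$, so the condition $\Pi v(0)=0$ gives $v_m(t)=\int_0^tg(s)\dd s$. Since
\[
 e^{-|t|/2}|v_m(t)|\le\int_\R e^{-|t-s|/2}\,e^{-|s|/2}|g(s)|\dd s,
\]
the same estimate holds for $l=m$. Squaring and summing over $l$ proves \eqref{eq:linear}.

\begin{thebibliography}{99}

\bibitem{Almgren1979}
F. J. Almgren, Jr.,
\emph{Dirichlet's problem for multiple valued functions and the regularity of mass minimizing integral currents},
in: Minimal Submanifolds and Geodesics, North-Holland, Amsterdam, 1979, 1--6.

\bibitem{AnderssonShahgholianWeiss2012}
J. Andersson, H. Shahgholian, and G. S. Weiss,
\emph{On the singularities of a free boundary through Fourier expansion},
Invent. Math. \textbf{187} (2012), 535--587.

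\bibitem{Aronsson1986}
G. Aronsson,
\emph{Construction of singular solutions to the $p$-harmonic equation and its limit equation for $p=\infty$},
Manuscripta Math. \textbf{56} (1986), 135--158.

\bibitem{ArroyoCalderParviainen2026}
\'A. Arroyo, J. Calder, and M. Parviainen,
\emph{A counterexample to the pointwise validity of an asymptotic mean value property for $p$-harmonic functions},
preprint, arXiv:2609.28069.

\bibitem{DanielliPetrosyan2006}
D. Danielli and A. Petrosyan,
\emph{Full regularity of the free boundary in a Bernoulli-type problem in two dimensions},
Math. Res. Lett. \textbf{13} (2006), no.~4, 667--681.

\bibitem{GarofaloLin1986}
N. Garofalo and F.-H. Lin,
\emph{Monotonicity properties of variational integrals, $A_p$ weights and unique continuation},
Indiana Univ. Math. J. \textbf{35} (1986), 245--268.

\bibitem{GranlundMarola2014}
S. Granlund and N. Marola,
\emph{On the problem of unique continuation for the $p$-Laplace equation},
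Nonlinear Anal. \textbf{101} (2014), 89--97.

\bibitem{IwaniecManfredi1989}
T. Iwaniec and J. J. Manfredi,
\emph{Regularity of $p$-harmonic functions on the plane},
Rev. Mat. Iberoam. \textbf{5} (1989), no.~1, 1--19.

\bibitem{KauranenSiltakoski2026}
E. Kauranen and J. Siltakoski,
\emph{Entire $p$-harmonic functions with an isolated critical point and failure of $C^1$-regularity of the natural gradient},
preprint, arXiv:2609.29122.

\bibitem{Kirchgassner1982}
K. Kirchg\"assner,
\emph{Wave-solutions of reversible systems and applications},
J. Differential Equations \textbf{45} (1982), 113--127.

\bibitem{LeeLee2026}
S.-C. Lee and T. Lee,
\emph{The $C^{p'}$-regularity conjecture near $p=2$},
preprint, arXiv:2609.09966.

\bibitem{Lindqvist2006}
P. Lindqvist,
\emph{Notes on the $p$-Laplace Equation},
Report 102, Department of Mathematics and Statistics, University of Jyv\"askyl\"a, 2006.

\bibitem{Manfredi1988}
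J. J. Manfredi,
\emph{$p$-harmonic functions in the plane},
Proc. Amer. Math. Soc. \textbf{103} (1988), 473--479.

\bibitem{Szego1975}
G. Szeg\H{o},
\emph{Orthogonal Polynomials}, 4th ed.,
Amer. Math. Soc. Colloq. Publ. 23, Providence, RI, 1975.

\bibitem{Weiss1999}
G. S. Weiss,
\emph{A homogeneity improvement approach to the obstacle problem},
Invent. Math. \textbf{138} (1999), 23--50.

\bibitem{Zhang2026}
Y. R.-Y. Zhang,
\emph{An Almgren-type formula for planar $p$-harmonic functions},
preprint, arXiv:2608.30847.

\end{thebibliography}
\end{document}
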